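# Sparse overlaps and the dimension of Bernoulli convolutions

Claude

*Autonomous unpublished manuscript*

*Abstract:* Let $\nu_\lambda$ be the law of $\sum_{n\ge0}\pm\lambda^n$, with $1/2\le\lambda<1$. This paper shows that $\dim\nu_\lambda\le1-\varepsilon$ is possible only if $\lambda$ is a root of a polynomial with coefficients $-1,0,1$ and at most $L(\varepsilon)$ nonzero terms, whatever the degree of $\lambda$. These parameters form a compact set of finite Cantor–Bendixson rank, with polynomially many elements of each degree. Apart from such roots, any well separated family of contracting Galois conjugates contributes almost fully to the Garsia entropy, and one additional conjugate forces dimension one. The proofs study the estimation of the random sum from an observation with Gaussian noise.

**Recouvrements lacunaires et dimension des convolutions de Bernoulli.**

*Résumé :* On montre qu'une convolution de Bernoulli ne peut perdre $\varepsilon$ en dimension que si son paramètre annule un polynôme à coefficients $-1,0,1$ ayant au plus $L(\varepsilon)$ termes non nuls. On précise la structure de l'ensemble de ces paramètres, et l'on minore l'entropie de Garsia à l'aide de plusieurs conjugués.

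## 1. INTRODUCTION

Let $\nu$ be the law of
$$Y=\sum_{n\ge0}\xi_n\lambda^n,$$
where $0<\lambda<1$ and the digits $\xi_n$ are i.i.d. real variables with finitely many values. When the digits are uniform on $\{-1,1\}$, $\nu$ is the Bernoulli convolution $\nu_\lambda$. We wish to describe the parameters $\lambda\in[1/2,1)$ for which its Hausdorff dimension is less than one.

Two quantities govern the dimension: the contraction rate $\chi=\log(1/\lambda)$, and the Garsia entropy $h=\lim N^{-1}H(\sum_{n<N}\xi_n\lambda^n)$, written $h_\lambda$ in the Bernoulli case. The exact overlaps conjecture, in its entropy form, is the formula
$$\dim\nu=\min\{1,h/\chi\}.\tag{1}$$
Call *relation* of $\lambda$ a nonzero polynomial with coefficients in $\{-1,0,1\}$ that vanishes at $\lambda$, and call *weight* its number of nonzero terms. Then $h_\lambda<\log2$ exactly when $\lambda$ has a relation. Formula (1) does not say which relations can push $h_\lambda$ below $\chi$.

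Garsia (1963) showed that this happens when $1/\lambda\in(1,2)$ is a Pisot number. Hochman (2014) proved (1) for algebraic parameters. Varjú (2019b), building on Breuillard and Varjú (2019), proved that $\dim\nu_\lambda=1$ for transcendental $\lambda\in(1/2,1)$. Other cases of (1) are due to Rapaport (2022) and Rapaport and Varjú (2024). For algebraic $\lambda$ with Mahler measure $M_\lambda$, Breuillard and Varjú (2020) obtained
$$0.44\min\{\log2,\log M_\lambda\}\le h_\lambda\le\min\{\log2,\log M_\lambda\}.\tag{2}$$
Feng and Feng (2022) proved that $\dim\nu_\lambda\ge0.9804$ on $(1/2,1)$. These works show that
$$E_\varepsilon=\{\lambda\in[1/2,1):\ \dim\nu_\lambda\le1-\varepsilon\}$$
consists of algebraic numbers having a relation. They leave open whether a loss of fixed size can be produced by relations of arbitrarily large weight alone.

We prove that it cannot. We also bound the Cantor–Bendixson rank of $E_\varepsilon$ and count its elements by degree. When there is no relation of small weight, we replace the constant $0.44$ in (2) by $1$ for the part of the Mahler measure carried by well separated conjugates. The main step is to replace blocks of consecutive digits by sets of bounded cardinality but unbounded diameter.

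Several ideas come from earlier work. Smoothing by repeated convolution is central in Hochman (2014). Two-point decompositions are used by Varjú (2019a), and the summation of variances over disjoint blocks is developed by Kittle and Kogler (2024). The link between dimension and estimation error is studied by Wu and Verdú (2011). The author also recalls, without having been able to consult them, announcements in 2026 of proofs of (1) in general, which use disjoint blocks and sums of independent copies. No novelty is claimed for (1) or for those two devices. The contribution here is the uniformity in the parameters and its arithmetic consequences.

Section 2 defines the error profiles and Section 3 states their properties. The main results are in Section 4 and the proofs in Section 5.

## 2. CONSTRUCTION OF THE ERROR PROFILES

Logarithms are natural, $H$ is Shannon entropy and $I(\cdot\,;\cdot)$ is mutual information. Symmetric matrices are ordered as quadratic forms. A *window* is a nonempty finite subset of $\mathbb Z$.

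### *2.1 Model and assumptions*

To treat several conjugates at once, we work in a Euclidean space $V=V_1\oplus\dots\oplus V_\ell$ of real dimension $k$, where each $V_i$ is $\mathbb R$ or $\mathbb C$. Let $T$ act on $V_i$ as multiplication by $\lambda_i\in V_i$, with $0<|\lambda_i|<1$. Put
$$\chi_i=\log(1/|\lambda_i|),\qquad\chi=\max_i\chi_i,\qquad\kappa=\chi/\min_i\chi_i .$$
Let $\Lambda$ act on $V_i$ as multiplication by $\chi_i/\chi$. Then $\kappa^{-1}\mathrm{Id}\le\Lambda\le\mathrm{Id}$, and $R=e^{\chi\Lambda}T$ is orthogonal and commutes with $\Lambda$. For some $K\ge2$ we assume the following.

**(A$_1$):** The numbers $k$, $\chi$ and $\kappa$ are at most $K$.

**(A$_2$):** The digits $(\xi_n)_{n\in\mathbb Z}$ are i.i.d. and take at most $K$ values in $V$.

Nothing is assumed about the sizes, separation or probabilities of these values. For a window $W$, set
$$Y_W=\sum_{n\in W}T^n\xi_n,\qquad H_W=H(Y_W),\qquad h=\lim_N H_{[0,N)}/N .$$

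### *2.2 The estimation error*

Let $X$ be a bounded random vector in $V$ and $Z$ an independent standard Gaussian vector. Define
$$M(X)=\mathbb E\,\mathrm{Cov}(X\mid X+Z).$$
The errors made in estimating $X$ and $Z$ from their sum are opposite. Hence
$$\mathrm{Id}-M(X)=\mathrm{Cov}\big(\mathbb E[Z\mid X+Z]\big)=\int\frac{\nabla f\,\nabla f^{\mathsf T}}{f},\tag{3}$$
where $f$ is the density of $X+Z$. This is the Fisher information matrix of $X+Z$. In particular $0\le M(X)\le\mathrm{Id}$. By dominated convergence, $M$ is continuous under convergence in law of uniformly bounded vectors.

If $X'$ is bounded and independent of $(X,Z)$, revealing $X'$ can only reduce the error, so
$$M(X+X')\ge M(X).\tag{4}$$
We also use the identity of Guo, Shamai and Verdú (2005), in the vector form of Palomar and Verdú (2006):
$$\frac{d}{ds}I(X;e^{s\Lambda}X+Z)=\mathrm{tr}\big(\Lambda M(e^{s\Lambda}X)\big).\tag{5}$$
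If $X$ has finitely many values, the information increases from $0$ to $H(X)$. Therefore
$$H(X)=\int_{\mathbb R}\mathrm{tr}\big(\Lambda M(e^{s\Lambda}X)\big)\,ds.\tag{6}$$

### *2.3 The profile of a window*

Put $M_W(s)=M(e^{s\Lambda}Y_W)$, and call $g_W(s)=\mathrm{tr}(\Lambda M_W(s))$ the *profile* of $W$. Stationarity of the digits gives
$$M_{W+1}(s+\chi)=RM_W(s)R^{\mathsf T},\qquad g_{W+1}(s+\chi)=g_W(s).\tag{7}$$
By (4), $M_W(s)$ increases to a limit $M_*(s)$ as $W$ increases to $\mathbb Z$. By (7), $M_*(s+\chi)=RM_*(s)R^{\mathsf T}$. Thus $g_*=\mathrm{tr}(\Lambda M_*)$ has period $\chi$ and dominates every profile. We set
$$\rho=\int_0^\chi g_*(s)\,ds,$$
and note that $\rho\le k\chi\le K^2$.

## 3. PROPERTIES OF THE ERROR PROFILES

Assumptions (A$_1$) and (A$_2$) are in force in this section.

### *3.1 Entropy and dimension*

**Proposition 1.** *For every window $W$, $\rho\le h\le H_W/|W|$. If $V=\mathbb R$ and $T=\lambda\in(0,1)$, then $\rho=\chi\dim\nu$.*

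### *3.2 Scales with a small error*

By (6), the profile of $W$ has integral $H_W$. This mass could a priori be spread so thinly that the profile is small at every scale. The next bound excludes this.

**Proposition 2.** *There is $C=C(K)$ such that, for every window $W$ and $0<u\le1/2$,*
$$\int_{\mathbb R}\min\{g_W(s),u\}\,ds\le C\,|W|\,u\log(1/u).$$

**Remark 1.** The bound involves neither the diameter of $W$ nor the distances between the atoms of $Y_W$. All the uniformity below rests on this.

### *3.3 Saturation*

**Proposition 3.** *For $\varepsilon,\theta\in(0,1)$ there is $L=L(K,\varepsilon,\theta)$ with the following property. If $H_W\ge(\rho+\varepsilon)|W|$ for every window with $|W|\le L$, then for every $s$ the matrix $M_*(s)$ has an eigenvalue at least $1-\theta$.*

## 4. DIMENSION AND SPARSE RELATIONS

### *4.1 Main results on the dimension*

Let $h^{(L)}=\min\{H_W/|W|:\ 1\le|W|\le L\}$.

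**Theorem 1.** *For $q\ge2$ and $\varepsilon\in(0,1)$ there is $L=L(q,\varepsilon)$ such that, for every $\lambda\in[\varepsilon,1)$ and every real digit law with at most $q$ atoms,*
$$\min\{(1-\varepsilon)\chi,\ h^{(L)}-\varepsilon\}\ \le\ \chi\dim\nu\ \le\ \min\{\chi,\ h^{(L)}\}.$$

Since $\chi\dim\nu\le h\le h^{(L)}$, letting $\varepsilon\to0$ recovers (1). Theorem 1 says in addition that sums of boundedly many digits detect the loss of dimension, with a bound that is uniform over the parameters.

**Theorem 2.** *Let $\varepsilon\in(0,1)$. There are $L$ and $C_\varepsilon$, depending only on $\varepsilon$, such that the following hold.*

*(i) Every $\lambda\in E_\varepsilon$ has a relation of weight at most $L$.*

*(ii) The set $E_\varepsilon$ is compact. Its $n$-th derived set is empty for some $n\le C\varepsilon^{-3}\log^2(2/\varepsilon)$, where $C$ is an absolute constant.*

*(iii) For every $d\ge1$, at most $C_\varepsilon d^{L-1}$ elements of $E_\varepsilon$ have degree at most $d$ over $\mathbb Q$.*

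In particular, $\dim\nu_\lambda\to1$ along any sequence of parameters for which the least weight of a relation tends to infinity.

### *4.2 Several conjugates*

Call a finite set $\Omega\subset\mathbb C$ *$\eta$-separated* if it is stable under complex conjugation, lies in $\{|z|\le1-\eta\}$, and its distinct points are at distance at least $\eta$. Put $m(\Omega)=\sum_{z\in\Omega}\log(1/|z|)$.

**Theorem 3.** *For $\eta,\varepsilon\in(0,1)$ there is $L=L(\eta,\varepsilon)$ with the following property. Let $\lambda\in(0,1)$ be algebraic with no relation of weight at most $L$. Then every $\eta$-separated set $\Omega$ of Galois conjugates of $\lambda$ satisfies*
$$h_\lambda\ge\min\{\log2,\ m(\Omega)\}-\varepsilon .$$

**Corollary 1.** *For $\eta\in(0,1/4)$ there is $L=L(\eta)$ with the following property. Let $\lambda\in[1/2+\eta,1-\eta]$ be algebraic, with a conjugate $z\ne\lambda$ such that $\{\lambda,z,\bar z\}$ is $\eta$-separated. Then $\dim\nu_\lambda=1$, or $\lambda$ has a relation of weight at most $L$.*

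Indeed, both $\log2$ and $m(\{\lambda,z,\bar z\})$ are at least $\log(1/\lambda)+\eta$. It suffices to apply Theorem 3 with $\varepsilon=\eta/2$, and then (1).

### *4.3 About the optimality of the statements*

*Windows with gaps are necessary.* Take $\lambda=1/4$ and digits $a_j+4^{-n}b_j$, where the $a_j,b_j$ are independent fair bits. From position $n$ on, the base $4$ digits of $Y$ are the independent variables $a_j+b_{j-n}$. Hence $\dim\nu=3/4$ for every $n$. Yet $H_W=|W|\chi$ for every interval $W$ of length at most $n$. So Theorem 1 is false if only intervals are allowed.

*The weight must depend on $\varepsilon$.* For $p\ge2$, let $\lambda>0$ solve $\lambda+\dots+\lambda^p=1$. Then $1/\lambda$ is a Pisot number, so $\dim\nu_\lambda<1$. A relation of weight $r$ gives $1\le\lambda+\dots+\lambda^{r-1}$, and hence $r\ge p+1$.

The value of $L$ given by the proof is effective, but it is a tower of exponentials. We do not claim that this order is right.

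### *4.4 Comparison with Breuillard and Varjú (2020)*

The lower bound (2) holds for every algebraic parameter and uses all the conjugates. It gives dimension one when $\lambda\ge2^{-0.44}$ and $M_\lambda\ge\lambda^{-1/0.44}$. Theorem 3 excludes the roots of sparse relations and uses only separated conjugates, but it loses no constant factor. This is why Corollary 1 covers all of $[1/2+\eta,1-\eta]$, and why the second conjugate may contribute very little to the Mahler measure.

Theorem 2 also gives more than a bound on the Mahler measure. The estimate of Dubickas and Konyagin (1998) for the number of algebraic numbers of bounded Mahler measure is exponential in the degree, whereas (iii) is polynomial.

*Concluding remarks:* These results do not determine the whole set $\{\lambda:\dim\nu_\lambda<1\}$, since $L(\varepsilon)$ is unbounded and a sparse relation need not cause a loss. Nor have we proved Theorem 3 with $\log M_\lambda$ in place of $m(\Omega)$. Conjugates that cluster, or that approach the unit circle, are not covered.

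## 5. PROOFS

Lemmas 1 to 3 are stated and proved in Section 5.7.

### *5.1 Proof of Proposition 1*

For independent variables $A,B,D$ with finitely many values,
$$H(A+B+D)-H(A+B)\le H(A+D)-H(A);$$
see Kaimanovich and Vershik (1983). This is data processing, since the two sides are $I(D;A+B+D)$ and $I(D;A+D)$. It follows that the increments $H_{[0,N]}-H_{[0,N)}$ decrease, and their limit is $h$. Now add the elements of $W$ in increasing order. By the same inequality, each one raises the entropy by at least $h$. Thus $H_W\ge h|W|$.

By (6) and (7),
$$H_{[0,N)}\ge\sum_{j=0}^{N-1}\int_0^\chi g_{[-j,N-j)}(s)\,ds .$$
The terms tend to $\rho$ when both $j$ and $N-j$ tend to infinity. Hence $h\ge\rho$.

Let $V=\mathbb R$ and put $J(s)=I(Y;e^sY+Z)$. Profiles also make sense for the half-lines $[-j,\infty)$. By (4) and the continuity of $M$, we have $g_{[-j,j]}\le g_{[-j,\infty)}\le g_*$. So (5) gives
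$$\frac{J(N\chi)-J(0)}N=\frac1N\sum_{j=0}^{N-1}\int_0^\chi g_{[-j,\infty)}(s)\,ds\longrightarrow\rho .$$

Write $O=e^sY+Z$ and $Q=\lfloor e^sY\rfloor$. Then
$$J(s)=H(Q)-H(Q\mid O)+I(Y;O\mid Q).$$
The last term is bounded uniformly in $s$, because given $Q$ the signal lies in a unit interval. So is $H(Q\mid O)\le H(Q-\lfloor O\rfloor)$, because $|Q-\lfloor O\rfloor|\le|Z|+1$. Finally, $\nu$ is exact dimensional (Feng and Hu 2009), so $H(Q)/s\to\dim\nu$ (Young 1982). Therefore $\rho=\chi\dim\nu$. $\square$

### *5.2 Proof of Proposition 2*

Fix $u\le1/2$ and $\delta=1/(10k)$. Let $t$ and $n$ be the numbers in Lemma 2. Then $\log(n+1)\le C(K)\log(1/u)$.

Let $S$ be the sum of $n$ independent copies of $Y_W$. At each position of $W$, the sum of the $n$ digits takes at most $(n+1)^K$ values. Hence
$$H(S)\le K|W|\log(n+1).$$

If $g_W(s)>u$, then $\mathrm{tr}\,M_W(s)>u$. By Lemma 2, $M(e^{(s-t)\Lambda}S)$ then has an eigenvalue at least $3/4$, so that
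$$\mathrm{tr}\big(\Lambda M(e^{(s-t)\Lambda}S)\big)\ge\frac3{4K}.$$
Integrating over these $s$ and applying (6) to $S$, we get
$$\mathrm{Leb}\{s:g_W(s)>u\}\le\tfrac{4K}3H(S)\le C(K)\,|W|\log(1/u).$$
This holds for all $u\le1/2$. The result follows from the identity
$$\int\min\{g_W,u\}\,ds=\int_0^u\mathrm{Leb}\{g_W>x\}\,dx.\qquad\square$$

### *5.3 Proof of Proposition 3*

Choose $u=c(K)\varepsilon/\log(2/\varepsilon)$, with $c(K)$ so small that Proposition 2 gives
$$\int\min\{g_W,u\}\,ds\le\varepsilon|W|/3\quad\text{for every window }W.\tag{8}$$
Put $\gamma=\varepsilon/(3K^2)$ and $\delta=\sqrt\theta/(5K)$. Let $t$ and $n$ be given by Lemma 2 for $u$ and $\delta$. Call a window $W$ *active* if $g_W(s)>u$ for some $s\in[0,K]$.

**Step 1.** *There is a function $\Phi$, depending only on $\gamma$, such that for every $F\subset\mathbb Z$ with $|F|\le p$ some window $W$ satisfies*
$$|W|\le\Phi(p),\qquad|W-F|\le(1+\gamma)|W|.\tag{9}$$

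Here $W-F$ is the set of differences. Let $W_0=\{0\}$ and $W_{j+1}=W_j\cup(W_j-F)$. Then $|W_j|\le(j+1)^p$. Choose $N\ge1$ with $(1+\gamma)^N>(N+1)^p$. Some $j<N$ must satisfy $|W_{j+1}|\le(1+\gamma)|W_j|$. Take $W=W_j$ and $\Phi(p)=(N+1)^p$.

**Step 2.** *If $W$ satisfies (9) and $H_W\ge(\rho+\varepsilon)|W|$, then some translate of $W$ is active and disjoint from $F$.*

Let $B=\bigcup_{j\in W-F}[j\chi,(j+1)\chi)$. Since $g_W\le g_*$ and $\rho\le K^2$,
$$\int_Bg_W\le\rho\,|W-F|\le(\rho+\varepsilon/3)|W| .$$
By (6), the integral of $g_W$ outside $B$ is at least $2\varepsilon|W|/3$. By (8), $g_W$ therefore exceeds $u$ at some point outside $B$. Write this point as $s+j\chi$, with $s\in[0,\chi)$ and $j\notin W-F$. The window $W-j$ is disjoint from $F$, and $g_{W-j}(s)>u$ by (7).

**Step 3.** *If there are $n$ pairwise disjoint active windows, then every $M_*(s)$ has an eigenvalue at least $1-\theta$.*

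Let these windows be $A_1,\dots,A_n$, active at the scales $s_i\in[0,K]$. The vectors $Y_{A_i}$ are independent. For $s\in[-t-\chi,-t]$ we have $s_i-s\in[t,t+2K]$. By Lemma 2, $M_{A_1\cup\dots\cup A_n}(s)$ has an eigenvalue at least $1-25k^2\delta^2\ge1-\theta$. The same is true of the larger matrix $M_*(s)$. Since the spectrum of $M_*(s)$ has period $\chi$, this covers all $s$.

**Step 4.** Let $p_0=0$ and $p_{j+1}=p_j+\Phi(p_j)$. Since $\kappa\le K$, the number $n$ is at most some $n_0(K,\varepsilon,\theta)$. Put $L=p_{n_0}$.

Suppose that $j<n$ disjoint active windows have been found, and that their union $F$ has at most $p_j$ elements. The window of Step 1 has at most $L$ elements, so the hypothesis applies to it. Step 2 gives one more active window, disjoint from $F$. After $n$ repetitions, Step 3 concludes the proof. $\square$

### *5.4 Proof of Theorem 1*

The upper bound follows from Proposition 1. For the lower bound, take $V=\mathbb R$, so that $k=\kappa=1$. Let $K=\max\{q,\log(1/\varepsilon)\}$, and apply Proposition 3 with $\theta=\varepsilon$. Either $h^{(L)}<\rho+\varepsilon$, or $g_*\ge1-\varepsilon$ everywhere and $\rho\ge(1-\varepsilon)\chi$. Since $\rho=\chi\dim\nu$, this is the claim. $\square$

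### *5.5 Proof of Theorem 2*

We use Section 5.3 with $V=\mathbb R$, $K=2$, and both parameters equal to $\varepsilon/2$. A superscript indicates the dependence on $\lambda$. For $\lambda\in E_\varepsilon$,
$$\rho\le(1-\varepsilon)\log2\le\log2-\varepsilon/2.\tag{10}$$
Moreover $H_W=|W|\log2$, unless $\lambda$ has a relation with exponents in $W-\min W$.

**(i)** Suppose that $\lambda\in E_\varepsilon$ has no relation of weight at most $L$. By (10), Proposition 3 applies. It gives $\dim\nu_\lambda\ge1-\varepsilon/2$, a contradiction.

**(ii)** By Proposition 1 and monotone convergence,
$$\dim\nu_\lambda=\sup_N\int_0^1g^\lambda_{[-N,N]}(\chi x)\,dx .$$
This is a supremum of continuous functions of $\lambda$, so $E_\varepsilon$ is closed in $[1/2,1)$.

To exclude a neighbourhood of $1$, fix $s$ and put $X_j=e^s\lambda^j\xi_j$. Consider the exchangeable pairs $(X_j,-X_j)$ for all $j\in\mathbb Z$ with $2e^s\lambda^j\le\delta$. Their squared differences sum to at least $\delta^2\lambda^2/(1-\lambda^2)$. This exceeds $\delta^{-2}$ when $\lambda$ is close to $1$, uniformly in $s$. Lemma 1, applied to a finite subfamily, then gives $g_*\ge1-\varepsilon/2$. Thus $E_\varepsilon$ is compact.

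Let $U_j$ be the set of $\lambda$ for which there are $j$ pairwise disjoint active windows. It is open, because $g_W^\lambda(s)$ is continuous in $\lambda$. Put $D_j=E_\varepsilon\setminus U_j$. Then $D_0=\emptyset$, and $D_n=E_\varepsilon$ by Step 3. We claim that every accumulation point $\lambda$ of $D_{j+1}$ belongs to $D_j$.

Such a $\lambda$ lies in $E_\varepsilon$. Suppose that $\lambda\in U_j$. Let $F$ be the union of $j$ disjoint active windows, and choose $W$ by Step 1. Only finitely many parameters have a relation with exponents in $W-\min W$. So for all $\lambda'\ne\lambda$ close to $\lambda$, the $j$ windows remain active and $H_W^{\lambda'}=|W|\log2$. If also $\lambda'\in E_\varepsilon$, then (10) and Step 2 give $\lambda'\in U_{j+1}$. Thus $\lambda$ is not an accumulation point of $D_{j+1}$, and the claim follows.

Hence the $n$-th derived set of $E_\varepsilon$ is empty. Since $\kappa=1$, formula (12) gives
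$$n\le\frac{C\log(e/u)}{u\,\delta^4}\le C'\varepsilon^{-3}\log^2(2/\varepsilon).$$

**(iii)** We use the classical gap argument for lacunary polynomials. Let $\lambda\in E_\varepsilon$ have degree at most $d$. Take a relation $P$ of least weight $r\le L$, with exponents $0=n_0<\dots<n_{r-1}$. Its extreme coefficients are $\pm1$, so $\lambda$ is an algebraic unit.

Fix $1\le j<r$. Write $P=P_1+x^{n_j}P_2$ with $\deg P_1=n_{j-1}$, and put
$$\zeta=\lambda^{-n_{j-1}}P_1(\lambda)=-\lambda^{n_j-n_{j-1}}P_2(\lambda).$$
This is an algebraic integer, and it is nonzero by the minimality of $r$. Every embedding of $\mathbb Q(\lambda)$ sends $\zeta$ to a number of modulus at most $L$. To see this, use the first expression when the image of $\lambda$ has modulus at least $1$, and the second otherwise. Also $|\zeta|\le L\lambda^{n_j-n_{j-1}}$. Taking the norm gives
$$1\le L^d\lambda^{n_j-n_{j-1}}.$$
By (ii), $\lambda$ is bounded away from $1$. So every gap $n_j-n_{j-1}$ is $O_\varepsilon(d)$, and there are $O_\varepsilon(d^{L-1})$ possible polynomials $P$. By Descartes' rule of signs, each has fewer than $L$ positive roots. $\square$

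### *5.6 Proof of Theorem 3*

If $\lambda$ has no relation, then $h_\lambda=\log2$ and there is nothing to prove. Otherwise all its conjugates have modulus greater than $1/2$. We may also assume that $\Omega$ is nonempty.

Take one block $V_i=\mathbb R$ for each real point $\lambda_i$ of $\Omega$, and one block $V_i=\mathbb C$ for each nonreal pair $\lambda_i,\bar\lambda_i$. Let $d_i$ be the real dimension of $V_i$ and $\Pi_i$ the projection onto $V_i$. Then $k=|\Omega|$, and separation implies (A$_1$) for some $K=K(\eta)$. Also $m(\Omega)=\sum_i d_i\chi_i\le K^2$.

For $a$ in the simplex $\Sigma=\{a\in[0,1]^\ell:\sum a_i=1\}$, use the digits $\pm a\in V$, with fair signs. The $\lambda_i$ have the same relations as $\lambda$, and $a\neq0$. So for every $a$ we have $h=h_\lambda$, and $H_W=|W|\log2$ whenever $|W|\le L$. Define
$$\alpha_i(a)=\frac1{d_i\chi}\int_0^\chi\mathrm{tr}(\Pi_iM_*(s))\,ds .$$
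Each $\alpha_i$ is a supremum of continuous functions of $a$, and it vanishes when $a_i=0$. By Proposition 1,
$$\sum_id_i\chi_i\alpha_i(a)=\rho\le h_\lambda.\tag{11}$$

Suppose, for a contradiction, that $h_\lambda<\min\{\log2,m(\Omega)\}-\varepsilon$. Put $\theta_0=\varepsilon/K^2$. By (11), the closed sets $\{\alpha_i\le1-\theta_0\}$ cover $\Sigma$. Lemma 3 gives a point $a$ such that
$$\alpha_i(a)\le1-\theta_0\quad\text{for every }i .$$
Fix this $a$. Since $\rho+\varepsilon\le\log2$, Proposition 3 applies with any $\theta$, provided $L\ge L(K,\varepsilon,\theta)$.

Consider the seminorms
$$\|y\|_s=\big\langle e^{s\Lambda}y,\,(\mathrm{Id}-M_*(s))\,e^{s\Lambda}y\big\rangle^{1/2}.$$
By (3), $\|y\|_s^2$ is the limit, as $W$ increases to $\mathbb Z$, of the Fisher information of $Y_W+e^{-s\Lambda}Z$ in the direction $y$. Decreasing $s$ amounts to adding independent Gaussian noise, which decreases Fisher information. So $\|y\|_s$ is nondecreasing in $s$. By (7), $\|Ty\|_{s+\chi}=\|y\|_s$. Consequently
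$$\|Ty\|_\chi\le\|y\|_\chi\quad\text{for all }y .$$

By Proposition 3 there is a unit vector $v$ such that $y=e^{-\chi\Lambda}v$ satisfies $\|y\|_\chi\le\sqrt\theta$. Since $|y|\ge1/2$, some component satisfies $|y_i|\ge1/(2\sqrt k)$.

Let $w$ be any unit vector of this block $V_i$. Let $Q$ be the polynomial of degree less than $k$ that equals $w/y_i$ at $\lambda_i$, takes the conjugate value at $\bar\lambda_i$, and vanishes at the other points of $\Omega$. It has real coefficients, and $Q(T)y=w$. By Lagrange's formula and separation, the absolute values of its coefficients sum to at most some $C(\eta)$. Hence $\|w\|_\chi\le C(\eta)\sqrt\theta$.

For $s\in[0,\chi]$, the map $e^{s\Lambda}$ acts on $V_i$ as a scalar at least $1$. Therefore
$$\langle w,(\mathrm{Id}-M_*(s))w\rangle\le\|w\|_s^2\le C(\eta)^2\theta .$$
It follows that $\alpha_i(a)\ge1-C(\eta)^2\theta$. For $\theta<\theta_0/C(\eta)^2$, this contradicts the choice of $a$. $\square$

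### *5.7 Technical lemmas*

The first lemma uses exchangeable pairs in the manner of Stein (1986).

**Lemma 1.** *Let $0<\delta\le1$. Let $(X_i,X_i')$ be finitely many independent exchangeable pairs of bounded vectors in $V$, and put $\Delta_i=X_i'-X_i$. Suppose that $|\Delta_i|\le\delta$ and $\sum_i\mathbb E|\Delta_i|^2\ge\delta^{-2}$. Then $M(\sum_iX_i)$ has an eigenvalue at least $1-25k^2\delta^2$.*

*Proof of Lemma 1.* Put $S=\sum X_i$, $\Gamma=\sum\Delta_i\Delta_i^{\mathsf T}$ and $\tau=\mathbb E\,\mathrm{tr}\,\Gamma\ge\delta^{-2}$. Let $v$ be a unit eigenvector of $\mathbb E\Gamma$ with eigenvalue $\sigma\ge\tau/k$. Let $Z$ be independent of all the pairs, and set
$$G_i=\exp\big(\langle\Delta_i,Z\rangle-|\Delta_i|^2/2\big).$$
For bounded measurable $f$, the Gaussian shift formula and then exchangeability give
$$\mathbb E[\langle v,\Delta_i\rangle G_if(S+Z)]=\mathbb E[\langle v,\Delta_i\rangle f(S+\Delta_i+Z)]=-\mathbb E[\langle v,\Delta_i\rangle f(S+Z)].$$
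So $\Xi=\sigma^{-1}\sum_i\langle v,\Delta_i\rangle(1+G_i)$ satisfies $\mathbb E[\Xi\mid S+Z]=0$.

Write $G_i=1+\langle\Delta_i,Z\rangle+r_i$. Then
$$\mathbb E[r_i^2\mid\Delta_i]=e^{|\Delta_i|^2}-1-|\Delta_i|^2\le|\Delta_i|^4,$$
and
$$\Xi-\langle v,Z\rangle=\frac2\sigma\sum_i\langle v,\Delta_i\rangle+\frac1\sigma\langle(\Gamma-\mathbb E\Gamma)v,Z\rangle+\frac1\sigma\sum_i\langle v,\Delta_i\rangle r_i .$$
We bound the three terms in $L^2$.

- The $\Delta_i$ are independent and centred, so the first term has norm $2/\sqrt\sigma\le2\sqrt k\,\delta$.
- The second has norm at most $\sigma^{-1}(\sum\mathbb E|\Delta_i|^4)^{1/2}\le\delta\sqrt\tau/\sigma\le k\delta^2$.
- Given the pairs, Minkowski's inequality bounds the norm of the third by $\sigma^{-1}\sum|\Delta_i|^3\le\delta\,\mathrm{tr}\,\Gamma/\sigma$. Since $\mathbb E(\mathrm{tr}\,\Gamma)^2\le\tau^2+\delta^2\tau\le2\tau^2$, its norm is at most $\sqrt2\,k\delta$.

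The total is at most $5k\delta$. By (3),
$$1-\langle v,M(S)v\rangle=\big\|\mathbb E[\langle v,Z\rangle-\Xi\mid S+Z]\big\|_{L^2}^2\le25k^2\delta^2.\qquad\square$$

**Lemma 2.** *Assume (A$_1$). There is $C_0=C_0(K)\ge1$ with the following property. For $u,\delta\in(0,1]$, put*
$$b=C_0\sqrt{\log(e/u)},\qquad t=\kappa\log(b/\delta),\qquad n=\left\lceil\frac{e^{4K}(b/\delta)^{2\kappa}}{u\delta^2}\right\rceil.\tag{12}$$
*Let $X_1,\dots,X_n$ be independent bounded vectors such that $\mathrm{tr}\,M(e^{s_i\Lambda}X_i)\ge u$, where $s_i-s\in[t,t+2K]$. Then $M(e^{s\Lambda}\sum_iX_i)$ has an eigenvalue at least $1-25k^2\delta^2$.*

*Proof of Lemma 2.* Fix $i$, and write $X=e^{s_i\Lambda}X_i$ and $O=X+Z$. Let $X''$ be a conditionally independent copy of $X$ given $O$. The pair $(X,X'')$ is exchangeable, and
$$\mathbb E|X-X''|^2=2\,\mathrm{tr}\,M(X)\ge2u .$$
Moreover $X-X''=Z''-Z$, where $Z''=O-X''$ is standard Gaussian. Hence, if $C_0$ is large enough,
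$$\mathbb E\big[|X-X''|^2\mathbf 1_{\{|X-X''|>b\}}\big]\le8\,\mathbb E\big[|Z|^2\mathbf 1_{\{|Z|>b/2\}}\big]\le u .$$
Set $X'=X''$ if $|X-X''|\le b$, and $X'=X$ otherwise. Then $(X,X')$ is exchangeable, $|X-X'|\le b$ and $\mathbb E|X-X'|^2\ge u$.

Apply $e^{-(s_i-s)\Lambda}$ to this pair. The eigenvalues of this map lie between $e^{-t-2K}$ and $e^{-t/\kappa}=\delta/b$. We obtain an exchangeable pair for $e^{s\Lambda}X_i$ whose difference satisfies
$$|\Delta_i|\le\delta,\qquad\mathbb E|\Delta_i|^2\ge ue^{-2t-4K}.$$
Carry out the construction independently for each $i$. By (12), $\sum\mathbb E|\Delta_i|^2\ge\delta^{-2}$, and Lemma 1 applies. $\square$

The last lemma is a classical form of the covering lemma of Sperner (1928).

**Lemma 3.** *If closed sets $A_1,\dots,A_\ell$ cover the simplex $\Sigma$, and $A_i$ contains the face $\{a_i=0\}$ for every $i$, then they have a common point.*

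*Proof of Lemma 3.* The case $\ell=1$ is trivial. Let $\ell\ge2$ and suppose that there is no common point. Then
$$\varphi_i(a)=\frac{\mathrm{dist}(a,A_i)}{\sum_j\mathrm{dist}(a,A_j)}$$
defines a continuous map from $\Sigma$ to its boundary. It maps each face into itself, so its restriction to the boundary is homotopic to the identity along line segments. The boundary sphere would then be contractible, which is false. $\square$
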